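\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,indentfirst}

\newcommand{\e}{\epsilon}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\Large Inviscid Limit, Vorticity Selection and Mass Transport of Steady Free Surface Navier-Stokes Waves of Small or Large Amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study which steady water waves are inviscid limits of travelling waves of the two-dimensional free surface Navier-Stokes equations over a no-slip bed. The vorticity layer at the free surface selects the vorticity of the whole fluid. Over a level bed, no irrotational Stokes wave is an inviscid limit, and the selected vorticity is a nonzero constant given by an explicit formula. Conversely, every nondegenerate selected wave with a nondegenerate bed layer is the limit of Navier-Stokes waves driven by a surface pressure that vanishes with the viscosity. No smallness of the wave and no surface tension are needed. In sufficiently deep water, these hypotheses hold at all but isolated points of a global curve of waves running from the flat state towards stagnation. In water of any depth they hold for small waves, and we prove Longuet-Higgins' mass transport formulas for amplitudes independent of the viscosity.
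\end{abstract}

\tableofcontents

\section{Introduction}

We consider periodic travelling waves on a two-dimensional layer of viscous fluid. In the frame of the wave, they solve the steady free surface Navier-Stokes equations
\begin{equation}\label{NS}
\left\{\begin{array}{ll}
\uu\cdot\nabla\uu+\nabla p=\e\triangle\uu+\e Ge_1,\quad \nabla\cdot\uu=0, & \text{in }\Omega,\\[4pt]
\uu=(c,0), & \text{on }\{z=0\},\\[4pt]
\uu\cdot\nn=0, & \text{on }\Sigma,\\[4pt]
p\nn-2\e\St\uu\,\nn=(g\eta+\mu\sin x)\nn, & \text{on }\Sigma.
\end{array}\right.
\end{equation}
Here $x\in\TT=\RR/2\pi\mathbb{Z}$, $\uu=(u,v)$, $\nn$ is the outward unit normal, and
\[
\Omega=\{0<z<\eta(x)\},\qquad \Sigma=\{z=\eta(x)\},\qquad \St\uu=\tfrac12(\nabla\uu+(\nabla\uu)^{\top}).
\]
The function $p$ is the pressure plus $gz$. Seen from the bed, the wave moves to the left with speed $c$. The term $\mu\sin x$ is an external pressure travelling with the wave. The force $\e G$ models a slight tilt, or the return pressure gradient in a closed tank; a level bed corresponds to $G=0$. Some forcing is necessary: if $\mu=G=0$, testing with $\uu-ce_1$ shows that $\uu$ is constant.

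Let $\av{\cdot}$ be the mean over $x\in\TT$. We normalize the flux and prescribe the depth $H$, the amplitude $\alpha$ and the phase:
\begin{equation}\label{Norm}
\int_0^{\eta}u\dd z=1,\qquad \av{\eta}=H,\qquad \av{\eta\cos x}=\frac{\alpha}{2},\qquad \av{\eta\sin x}=0.
\end{equation}
The data are $\e,H,\alpha,G$. The unknowns are $\uu,p,\eta$ and the constants $c,g,\mu$. Since the wavelength and the flux fix the units, the determination of $g$ is the dispersion relation.

For $\e=\mu=0$, and without the no-slip condition, (\ref{NS}) becomes the steady water wave problem. In that problem the vorticity is an arbitrary function of the stream function. We ask which of its solutions are limits of solutions of (\ref{NS}) as $\e\to0$.

\subsection{Survey of Earlier Work}

The theory of irrotational steady waves began with Stokes \cite{St}. For waves with a prescribed vorticity function, see Dubreil-Jacotin \cite{DJ} for small amplitude, and Constantin and Strauss \cite{CS} and Constantin, Strauss and V\u{a}rv\u{a}ruc\u{a} \cite{CSV} for large amplitude.

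For viscous fluids, forced travelling waves were constructed by Leoni and Tice \cite{LT}, and in the periodic and inclined settings by Koganemaru and Tice \cite{KT}. These are small solutions at fixed viscosity.

For the initial value problem, Masmoudi and Rousset \cite{MR} proved the inviscid limit on a finite time interval. Wu \cite{Wu} studied the vorticity in this limit. He uses the vanishing of the tangential stress as a Dirichlet condition for the vorticity, and follows the trajectories to obtain a heat equation. The discrepancy between this boundary value and the Euler vorticity then produces a strong vorticity layer. This idea is our starting point.

For steady flows with closed streamlines in fixed domains, the selection of vorticity is the subject of Prandtl-Batchelor theory \cite{Ba,FL}. The periodic boundary layer problem was studied by Drivas, Iyer and Nguyen \cite{DIN}, and selection theorems were proved by Gui, Xie and Xu \cite{GXX}. Navier-Stokes solutions near rigid rotations or Couette flows were constructed, for example, by Fei, Gao, Lin and Tao \cite{FGLT} and by Chen, Wang and Wang \cite{CWW}. In these constructions a leading order velocity layer, when present, is small.

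On the formal side, Longuet-Higgins \cite{LH1} predicted in 1953 that an arbitrarily small viscosity changes the drift of the particles under a wave at leading order. He derived the interior drift profile for amplitudes much smaller than the thickness $\sqrt\e$ of the boundary layers, whereas real waves are in the opposite regime. See \cite{LH2,FM} for formal treatments of the surface layer of steep waves. To our knowledge, no nontrivial periodic Euler wave has previously been shown to be a limit of Navier-Stokes travelling waves, and these predictions have not been proved.

\subsection{Formulation of the Problem and Motivations}

Let $\psi$ be the stream function, with $\uu=(\psi_z,-\psi_x)$, $\psi=0$ on the bed and $\psi=1$ on $\Sigma$. We call $\omega=\triangle\psi$ the vorticity. If $u>0$, we write the streamlines as $z=h(x,\psi)$, as in \cite{DJ}. This is the steady counterpart of Lagrangian coordinates, and it maps $\Omega$ to $\DD=\TT\times(0,1)$. We write $\partial=(\partial_x,\partial_\psi)$ for the gradient in $\DD$, and keep $\nabla$ for the variables $(x,z)$. With $q=|\uu|$ and $K=q^2/2$, we have
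\begin{equation}\label{Hod}
u=\frac1{h_\psi},\qquad v=\frac{h_x}{h_\psi},\qquad K=\frac{1+h_x^2}{2h_\psi^2},\qquad \omega=K_\psi-v_x .
\end{equation}
We also set
\[
a=\frac{1+h_x^2}{h_\psi},\quad A=\begin{pmatrix}h_\psi&-h_x\\-h_x&a\end{pmatrix},\quad \binom IJ=A\,\partial\omega,\quad \kappa=\frac{h_{xx}}{(1+h_x^2)^{3/2}},\quad s=\frac1c .
\]
Appendix A shows that (\ref{NS}), (\ref{Norm}) with $u>0$ are equivalent to the following system, in which $\eta=h(\cdot,1)$:
\begin{equation}\label{Sys}
\left\{\begin{array}{ll}
R_0:=\omega_x-\e(I_x+J_\psi)=0, & \text{in }\DD,\\[4pt]
R_1:=\omega+2\kappa q=0, & \psi=1,\\[4pt]
R_2:=\partial_x\Big(K+gh+\mu\sin x-\dfrac{2\e q_x}{\sqrt{1+h_x^2}}\Big)-\e(J+G)=0, & \psi=1,\\[10pt]
R_3:=(h,\ h_\psi-s)=0, & \psi=0,\\[4pt]
R_4:=(\av{\eta}-H,\ \av{\eta\cos x}-\alpha/2,\ \av{\eta\sin x})=0. &
\end{array}\right.
\end{equation}
Three observations lead to the limit problem.

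1. The condition $R_1=0$ is the Dirichlet condition for the vorticity. For steady plane flows this formula is classical, see \cite{LH2}. An Euler wave has $\omega=F(\psi)$, which is constant on $\Sigma$, so there is a discrepancy. In the variable $Y=(1-\psi)/\sqrt\e$, the resulting layer solves a heat equation:
\begin{equation}\label{Top}
\vartheta_x=a(x,1)\vartheta_{YY},\qquad \vartheta(x,0)=-F(1)-2\kappa q,\qquad \vartheta(x,\infty)=0 .
\end{equation}

2. In contrast with \cite{Wu}, the time variable $x$ of this heat equation is periodic. The layer can therefore decay only if the discrepancy has zero weighted mean. Together with the mean of the vorticity equation, this gives the \emph{selection rule}
\begin{equation}\label{Sel}
\av{a}F'=-G\quad\text{for }0<\psi<1,\qquad \av{a(F+2\kappa q)}=0\quad\text{at }\psi=1 .
\end{equation}
A \emph{selected wave} is a pair $(h,g)$, with $h\in C^\infty(\overline\DD)$ and $h_\psi>0$, for which there are $F$ satisfying (\ref{Sel}) and $B\in\RR$ with
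\begin{equation}\label{Euler}
\omega=F(\psi),\qquad h|_{\psi=0}=0,\qquad (K+gh)|_{\psi=1}=B,\qquad R_4=0 .
\end{equation}

3. The wave has velocity $U=u|_{\psi=0}$ at the bed, and a Prandtl layer must join $U$ to $c$. A \emph{bed layer} is a pair $(\beta,c)$ that solves, with $Y=\psi/\sqrt\e$,
\begin{equation}\label{Bed}
\beta_x=V\beta_{YY},\qquad V=\sqrt{U^2+2\beta}>0,\qquad V(x,0)=c,
\end{equation}
where $\beta$ is smooth on $\TT\times[0,\infty)$ and decays exponentially with all its derivatives.

Let $\Sch$ be the Fr\'echet space of smooth functions on $\TT\times[0,\infty)$ that decay rapidly with all derivatives. Dots denote variations. A selected wave is \emph{nondegenerate} if the linearization of (\ref{Sel}), (\ref{Euler}) in $(h,F,g,B)$, with an additional unknown term $\dot\mu\sin x$ in the Bernoulli condition, has only the zero solution. A bed layer is \emph{nondegenerate} if the linearization of (\ref{Bed}) in $(\beta,c)$, at fixed $U$, has only the zero solution in $\Sch\times\RR$.

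\subsection{Main Results on the Inviscid Limit}

The first theorem gives necessary conditions. In it, all fields are extended by zero outside the fluid.

\begin{theorem}\label{Thm1}
Fix $G$. Let $(\uu_j,\eta_j)$ be smooth solutions of (\ref{NS}) with flux $1$ and arbitrary parameters $\e_j>0,c_j,g_j,\mu_j$. Assume that $\eta_j\to\eta$ uniformly and that $\uu_j\to\uu$ boundedly and almost everywhere. Assume that $\eta>0$ is smooth, and that $\uu$ is a steady Euler flow, smooth in $\overline\Omega$ and tangent to $\partial\Omega$.

(1) If $G=0$ and $\uu$ is irrotational, then $\uu$ and $\eta$ are constant.

(2) If $u>0$ in $\overline\Omega$ and $\St\uu_j\to\St\uu$ in $L^2(\{z>z_0\})$ for every $z_0>0$, then (\ref{Sel}) holds.
\end{theorem}

The main theorem is the converse.

\begin{theorem}\label{Thm2}
Let $(h^0,g^0)$ be a nondegenerate selected wave with a nondegenerate bed layer $(\beta,c^0)$. For all small $\e>0$, the problem (\ref{NS}), (\ref{Norm}) has a smooth solution with $u^\e>0$ such that
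\begin{gather*}
(c^\e,g^\e,\mu^\e)=(c^0,g^0,0)+O(\sqrt\e),\\
h^\e=h^e_\e(x,\psi)+\sqrt\e\,h^b_\e\Big(x,\frac{\psi}{\sqrt\e}\Big)+\e\,h^t_\e\Big(x,\frac{1-\psi}{\sqrt\e}\Big),\\
(h^e_\e,h^b_\e,h^t_\e)=(h^0,h^b_0,h^t_0)+O(\sqrt\e)\quad\text{in }C^\infty(\overline\DD)\times\Sch\times\Sch .
\end{gather*}
The limit profiles are given by $\partial_Yh^b_0=1/V-1/U$ and $-(au^2)|_{\psi=1}\,\partial_Y^2h^t_0=\vartheta$, where $\vartheta$ solves (\ref{Top}).
\end{theorem}

\begin{remark}
(i) In particular $\eta^\e=\eta^0+O(\sqrt\e)$ in $C^\infty(\TT)$, and uniformly in $\DD$,
\[
\uu^\e=\uu^0+\big(V(x,\psi/\sqrt\e)-U(x)\big)e_1+O(\sqrt\e).
\]
For $\psi\ge\frac12$ we have $\omega^\e=F(\psi)+\vartheta(x,(1-\psi)/\sqrt\e)+O(\sqrt\e)$. Unless the surface is flat, $\kappa$ changes sign and so $\vartheta\ne0$. The vorticity layer is then strong in the sense of \cite{Wu}.

(ii) If $G=0$, then $F$ is a constant $\varpi$. On the surface $a\kappa q=q^2\partial_x\arctan\eta'$ and $(q^2)_x=-2g\eta'$. An integration by parts turns (\ref{Sel}) into
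\begin{equation}\label{Vort}
\varpi\int_\Sigma q\dd\ell=-4g\int_\TT\eta'\arctan\eta'\dd x ,
\end{equation}
where $\ell$ is arc length. Thus $\varpi<0$ for every nonflat gravity wave.
\end{remark}

\subsection{Main Results on Large Waves and Mass Transport}

The next two theorems verify the hypotheses of Theorem \ref{Thm2}.

\begin{theorem}\label{Thm3}
There is an absolute constant $H_0$ with the following property. Let $G=0$ and $H\ge H_0$. There is a continuous curve $(h(t),g(t))$, $t\ge0$, of selected waves of depth $H$, starting from the flat state, such that:

(1) for $t>0$ the wave is even, its surface decreases from crest to trough, and $\alpha(t)>0$, $g(t)>0$, $\varpi(t)<0$;

(2) the waves come arbitrarily close to stagnation, that is, $\inf_{t}\min_{\overline\DD}u=0$;

(3) outside a set of $t$ with no finite accumulation point, the wave is nondegenerate and has a nondegenerate bed layer. It is therefore an inviscid limit as in Theorem \ref{Thm2}.
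\end{theorem}

A particle on the streamline $\psi$ crosses one wavelength in time $2\pi\av{h^\e_\psi}$. Its mean velocity relative to the bed, measured in the direction of propagation, is the \emph{mass transport velocity}
\[
\mathcal U^\e(\psi)=c^\e-\av{h^\e_\psi}^{-1}.
\]

\begin{theorem}\label{Thm4}
Fix $H>0$ and $G_0\in\RR$, and put $c_0=1/H$. For all small $\alpha>0$ and $G=\alpha^2G_0$, there is a nondegenerate selected wave with a nondegenerate bed layer, and
\[
\eta=H+\alpha\cos x+O(\alpha^2),\qquad c=c_0+O(\alpha^2),\qquad g=c_0^2\coth H+O(\alpha^2).
\]
Put $k=\alpha/\sinh H$, $y=H\psi$ and $r=Y/\sqrt{2c_0}$. For $0<\psi\le1$ and $Y\ge0$, the Navier-Stokes waves of Theorem \ref{Thm2} satisfy
\begin{align}
\lim_{\e\to0}\mathcal U^\e(\psi)&=\frac{c_0k^2}{4}\big(2\cosh2y+3+4y\sinh2H\big)-G\Big(Hy-\frac{y^2}2\Big)+O(\alpha^4),\label{LHin}\\
\lim_{\e\to0}\mathcal U^\e(\sqrt\e\,Y)&=\frac{c_0k^2}{4}\big(5-8e^{-r}\cos r+3e^{-2r}\big)+O(\alpha^4).\label{LHbed}
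\end{align}
\end{theorem}

\begin{remark}
(i) To leading order, the drift just above the bed layer is $\frac54c_0k^2$, and its gradient at the surface is $4c_0\alpha^2\coth H$, twice Stokes' value. The leading part of (\ref{LHin}) has zero net flux when
\[
G=\frac{3c_0k^2}{4H^3}\big(\sinh2H+3H+2H^2\sinh2H\big).
\]
It is then the ``conduction solution'' of \cite{LH1}. Here it is obtained for $\alpha\gg\sqrt\e$.

(ii) The admissible range of $\e$ depends on the wave. We make no claim about the exceptional points in Theorem \ref{Thm3}, or about dynamical stability. For $H<H_0$ we verify the hypotheses of Theorem \ref{Thm2} only at small amplitude.
\end{remark}

The difficulty in Theorem \ref{Thm2} is to invert the linearized operator when neither the wave nor the layers are small. Energy estimates bound all tangential derivatives by a low norm, but they do not close. We use them to show that an approximate null vector splits into a smooth part and two boundary layers. The limit operator acts on such triples and is invertible, which rules out approximate null vectors. The inverse is then bounded by a power of $1/\e$. This is enough, because the same limit operator produces approximate solutions of infinite order.

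Section 2 proves Theorem \ref{Thm1}. Sections 3 and 4 prove Theorem \ref{Thm2}. Small waves are treated in Section 5 and large waves in Section 6. Appendix A derives (\ref{Sys}) and its weak form.

\section{Selection of Vorticity Caused by the Stress-Free Surface}

This section uses the physical variables. Its basis is an identity that contains neither the viscosity nor the normal stress.

\begin{lemma}\label{LemId}
Let $f$ be smooth with $f(0)=0$. Every smooth solution of (\ref{NS}) with flux $1$ satisfies
\begin{equation}\label{Id}
Q_f(\uu):=2\int_\Omega f(\psi)|\St\uu|^2+f'(\psi)\,\uu\cdot\St\uu\,\nabla\psi=2\pi G\int_0^1f .
\end{equation}
\end{lemma}

\begin{proof}
Test the momentum equation with $\ww=f(\psi)\uu$. This field is divergence free, is tangent to $\Sigma$ and vanishes on the bed. Hence $(\uu\cdot\nabla\uu+\nabla p)\cdot\ww=\nabla\cdot((p+K)\ww)$ integrates to zero. The viscous term leaves no boundary contribution, because the tangential stress vanishes. Dividing by $\e$, we get $2\int\St\uu:\nabla\ww=G\int f(\psi)\psi_z$, which is (\ref{Id}).
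\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
The stream functions $\psi_j$ are uniformly Lipschitz, and converge to $\psi$ locally uniformly in $\Omega$.

(1) Take $f=\psi^2$. By (\ref{Id}), $\|\psi_j\St\uu_j\|_{L^2}\le2\|\uu_j\|_{L^4}^2$. Since $\psi>0$ in $\Omega$ by the maximum principle, $\psi_j\St\uu_j$ converges weakly in $L^2$ to $\psi\St\uu$. Also $\uu_j\otimes\nabla\psi_j$ converges strongly in $L^2$. Lower semicontinuity gives $Q_f(\uu)\le0$.

On the other hand, $\triangle\uu=0$, the matrix $\nabla\uu$ is symmetric, and $\partial_z|\uu|^2=0$ on the bed. Therefore
\[
Q_f(\uu)=2\int_\Sigma\uu\cdot\St\uu\,\nn\dd\ell=\int_\Sigma\partial_\nn|\uu|^2\dd\ell=2\int_\Omega|\nabla\uu|^2 .
\]
So $\uu$ is constant, and then so is $\eta$.

(2) If $f$ is supported in $(0,\infty)$, we can pass to the limit in (\ref{Id}). The limit flow has $\omega=F(\psi)$ and $\uu\cdot\triangle\uu=F'q^2$. On $\Sigma$ we have $2\uu\cdot\St\uu\,\nn=q(\omega+2\kappa q)$ by (\ref{Stress}). Since $q^2\dd z=a\dd\psi$ and $q\dd\ell=a\dd x$, integration by parts gives
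\[
-\int_0^1fF'\av a\dd\psi+f(1)\av{a(F+2\kappa q)}\big|_{\psi=1}=G\int_0^1f .
\]
As $f$ is arbitrary, (\ref{Sel}) follows.
\end{proof}

\section{Boundary Layers and Approximate Solutions of Infinite Order}

In Sections 3 and 4 we assume the hypotheses of Theorem \ref{Thm2} and put $\delta=\sqrt\e$. A family in a Fr\'echet space is $O(\delta^n)$ if every seminorm of it is $O(\delta^n)$. It is $O(\delta^\infty)$ if this holds for all $n$. For functions on $\DD$ or $\TT$, the space is $C^\infty$ unless we say otherwise.

\subsection{The Periodic Heat Equation}

Both layers are governed by the following model. Let $\mathcal C^{\sigma}_\gamma$ be the space of $w$ for which $e^{\gamma Y}w$ lies in the parabolic H\"older space $C^{\sigma/2,\sigma}_{x,Y}(\TT\times[0,\infty))$.

\begin{lemma}\label{LemHeat}
Let $b\in C^\infty(\TT)$ be positive, $f\in\Sch$ and $f_0\in C^\infty(\TT)$. The problem
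\[
w_x-bw_{YY}=f,\qquad w(\cdot,0)=f_0
\]
has a solution in $\Sch$ if and only if $\av{bf_0}=-\int_0^\infty Y\av f\dd Y$. Decaying solutions are unique. The same holds, with a bounded solution operator, for $f\in\mathcal C^{1/2}_\gamma$, $f_0\in C^{5/4}(\TT)$ and $w\in\mathcal C^{5/2}_\gamma$, provided that $0<\gamma<\gamma_0:=(2\av b)^{-1/2}$.
\end{lemma}

\begin{proof}
The variable $t=\int_0^xb$ has period $2\pi\av b$, and the equation becomes $w_t-w_{YY}=f/b$. Expand in Fourier series in $t$.

The zero mode satisfies $-\av{bw}_{YY}=\av f$. This has exactly one decaying solution, and its value at $Y=0$ gives the stated condition.

The other modes are uniquely solvable for any boundary value. Their Green functions are bounded by $Ce^{-\gamma_0|Y-Y'|}$, uniformly in the mode. This bounds $\|w(\cdot,Y)\|_{L^2}$ with polynomial weights or with the weight $e^{\gamma Y}$. Local parabolic estimates give the bounds on the derivatives.
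\end{proof}

\subsection{Boundary Layer Profiles and the Limit Operator}

For $f=(f^e,f^b,f^t)\in\mathcal P:=C^\infty(\overline\DD)\times\Sch\times\Sch$, which may depend on $\e$, define
\[
[f]_{m,n}=f^e(x,\psi)+\delta^mf^b\Big(x,\frac\psi\delta\Big)+\delta^nf^t\Big(x,\frac{1-\psi}\delta\Big).
\]
The profiles are determined by their sum, in the following sense:
\begin{equation}\label{Uniq}
f=O(\delta^{-N})\ \text{ and }\ [f]_{m,n}=O(\delta^\infty)\quad\Longrightarrow\quad f=O(\delta^\infty).
\end{equation}
Indeed, on $\sqrt\delta\le\psi\le1-\sqrt\delta$ the two layers are $O(\delta^\infty)$, and hence so is $f^e$. Taylor's formula of arbitrarily high order extends this bound on $f^e$ to $\overline\DD$. It follows that $f^b$ and $f^t$ are $O(\delta^\infty)$ for $Y\le1/(2\delta)$. For larger $Y$ this follows from their rapid decay.

The means of $R_0$ and $R_2$ carry a factor $\e$, which has to be removed. Put $M(\psi)=\av J+G$. Then $\av{R_0}=-\e M'$ and $\av{R_2}=-\e M(1)$, so (\ref{Sys}) is equivalent to the vanishing of
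\[
\mathcal R_\e(h,\lambda)=\big(R_0-\av{R_0},\ M,\ R_1,\ R_2-\av{R_2},\ R_3,\ R_4\big),\qquad \lambda=(s,g,\mu).
\]
Moreover $\mathcal R_\e=O(\delta^\infty)$ if and only if all $R_i$ are $O(\delta^\infty)$. The same is true of their linearizations.

Let $\mathcal X=\mathcal P\times\RR^3$, and for $\Phi=(f,\lambda)\in\mathcal X$ put $[\Phi]=([f]_{1,2},\lambda)$. Let $\mathcal Y$ be the corresponding Fr\'echet space of residuals. The first entry of $\Xi\in\mathcal Y$ is a triple in $\mathcal P$ with zero mean in $x$, and the second is a triple independent of $x$. The remaining entries are smooth functions on $\TT$ (the fourth with zero mean) and a vector in $\RR^3$. We define $[\Xi]$ by applying $[\cdot]_{-1,0}$ to the first entry and $[\cdot]_{-2,-1}$ to the second.

By (\ref{Sel}) and Lemma \ref{LemHeat}, the problem (\ref{Top}) has a unique solution $\vartheta\in\Sch$. Hence $\Phi_0=(h^0,h^b_0,h^t_0,1/c^0,g^0,0)\in\mathcal X$ is well defined.

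\begin{lemma}\label{LemSym}
There is a continuous linear map $\mathcal L:\mathcal X\to\mathcal Y$, independent of $\e$, such that for all families $\Phi=\Phi_0+O(\delta)$ and $\Psi=O(1)$ in $\mathcal X$,
\[
\mathcal R_\e([\Phi])=[O(\delta)],\qquad \mathcal R_\e'([\Phi])[\Psi]=[\mathcal L\Psi+O(\delta)].
\]
The remainders are uniform when $(\Phi-\Phi_0)/\delta$ and $\Psi$ range over bounded sets.
\end{lemma}

\begin{proof}
We use three rules. First, $\partial_\psi[f]_{m,n}=[(f^e_\psi,f^b_Y,-f^t_Y)]_{m-1,n-1}$. Second, if $f^e$ is extended smoothly to $\psi\ge0$ with compact support and $w\in\Sch$, then $f^e(x,\delta Y)w=f^e(x,0)w+O(\delta)$ in $\Sch$, and likewise at the surface. Third, a product of a bed layer and a surface layer is $O(\delta^\infty)$, and can be put into the outer profile.

Together with Taylor's formula, these rules give, for $f=O(1)$ and any smooth function $\Theta$,
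\[
\Theta([f]_{0,1})=\Big[\Big(\Theta(f^e),\ \Theta(f^e|_{0}+f^b)-\Theta(f^e|_{0}),\ \Theta'(f^e|_{1})f^t\Big)+O(\delta)\Big]_{0,1}.
\]
Let $h=[(h^e,h^b,h^t)]_{1,2}$. Then $\partial h$ has type $(0,1)$, and $h_\psi$ is bounded below because $V$ is positive and bounded. So $K,v,A$ have type $(0,1)$, $\omega$ has type $(-1,0)$, and $I,J$ have type $(-2,-1)$. Define
\[
\frac1U=h^e_\psi|_0,\qquad \frac1V=\frac1U+h^b_Y,\qquad \beta=\frac{V^2-U^2}2,\qquad \vartheta=-(au^2)|_1\,h^t_{YY},
\]
where $a,u$, and the other outer quantities below, are computed from $h^e$. The leading profiles of $\omega$ are $(\omega^e,\beta_Y,\vartheta)$. Up to $O(\delta)$, the entries of $\mathcal R_\e$ have the profiles
\begin{equation}\label{Table}
\begin{array}{ll}
R_0-\av{R_0}: & \big(\omega^e_x,\ \ \Pi\,\partial_Y(\beta_x-V\beta_{YY}),\ \ \Pi(\vartheta_x-a\vartheta_{YY})\big),\\[4pt]
M: & \big(\av{J^e}+G,\ \ \av{V\beta_{YY}},\ \ -\av{a\vartheta_Y}\big),\\[4pt]
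R_1: & (\omega^e+2\kappa q)|_1+\vartheta|_{Y=0},\\[4pt]
R_2-\av{R_2}: & \partial_x(K+gh^e+\mu\sin x)|_1,\\[4pt]
R_3: & \big(h^e|_0,\ 1/V|_{Y=0}-s\big),
\end{array}
\end{equation}
and $R_4$ is evaluated at $\eta=h^e|_1$. Here $\Pi$ removes the mean in $x$, and $a=a|_1$ in the surface entries. In the bed entries we have dropped factors $1+(h^e_x|_0)^2$, which change neither the value nor the derivative at $\Phi_0$.

The expressions (\ref{Table}) vanish at $\Phi_0$, which proves the first claim. Let $\mathcal L$ be their derivative at $\Phi_0$. The same rules, applied to the linearized residual, prove the second claim.
\end{proof}

\begin{lemma}\label{LemIso}
The operator $\mathcal L$ is an isomorphism of Fr\'echet spaces.
\end{lemma}

\begin{proof}
By the open mapping theorem it suffices to prove that $\mathcal L$ is bijective. Since $\partial_Y$ is an automorphism of $\Sch$, we may use $\dot\beta,\dot\vartheta$ as unknowns in place of $\dot h^b,\dot h^t$. For the same reason, prescribing the layer entries in the first two rows of (\ref{Table}) amounts to prescribing the variations of $\beta_x-V\beta_{YY}$ and of $\vartheta_x-a\vartheta_{YY}$ in $\Sch$.

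\emph{The surface layer.} The equations are
\[
\dot\vartheta_x-a\dot\vartheta_{YY}=\dot a\vartheta_{YY}+\text{data},\qquad \dot\vartheta|_{Y=0}=-(\omega^e+2\kappa q)\dot{\ }+\text{data}.
\]
We have $\int_0^\infty Y\vartheta_{YY}\dd Y=\vartheta|_{Y=0}=-(\omega^e+2\kappa q)|_1$. So Lemma \ref{LemHeat} gives a unique solution exactly when the variation of $\av{a(\omega^e+2\kappa q)}|_1$ equals a number determined by the data.

\emph{The outer flow.} Put $\varphi=\dot h^e$, and let $\mathcal A$ be the positive definite matrix in (\ref{Hess}). The first row of (\ref{Table}) says that $\dot\omega^e=\dot F(\psi)+\text{data}$. The second row and the condition just found are the linearization of (\ref{Sel}) with sources. They express $\dot F$ through $\varphi$ and the data, and $\varphi\mapsto\dot F$ is compact from $C^{2,1/2}$ to $C^{1/2}$. The remaining equations are
\[
-\partial\cdot(\mathcal A\,\partial\varphi)-\dot F=\text{data},\qquad \big(-(\mathcal A\,\partial\varphi)_2+g\varphi+\dot gh^0\big)\big|_1+\dot\mu\sin x-\dot B=\text{data},
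\]
with a Dirichlet condition at $\psi=0$ and the three conditions from $R_4$. This is an elliptic Dirichlet-conormal problem with a compact perturbation, three scalar unknowns and three scalar conditions. It has index zero, and it is injective by nondegeneracy. Its solutions are smooth by elliptic regularity.

\emph{The bed layer.} Now $\dot U$ is known, and we must solve
\begin{equation}\label{LinBed}
\dot\beta_x-V\dot\beta_{YY}-V^{-1}\beta_{YY}\dot\beta=f,\qquad \dot\beta|_{Y=0}+c^3\dot s=f_0 .
\end{equation}
Uniqueness is the nondegeneracy of the layer. For existence, fix a small $\gamma>0$ and consider, on $\mathcal C^{5/2}_\gamma\times\RR$ and with the same boundary condition, the operators
\[
\partial_x-\big(U+\tau(V-U)\big)\partial_Y^2-\tau V^{-1}\beta_{YY},\qquad 0\le\tau\le1 .
\]
For $\tau=0$ the problem is an isomorphism by Lemma \ref{LemHeat}, since $\dot s$ absorbs the solvability condition. For any $\tau$, apply that lemma where $Y$ is large and the perturbation is small, and apply local Schauder estimates elsewhere. This bounds $\dot\beta$ by the data, $|\dot s|$ and $\sup_{Y\le Y_0}|\dot\beta|$, for some $Y_0$. The operators are therefore semi-Fredholm, and all have index zero. Thus (\ref{LinBed}) is solvable for $f\in\mathcal C^{1/2}_\gamma$.

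For $f\in\Sch$, first solve the problem with $\tau=0$ in $\Sch$. The error decays exponentially with all derivatives, so it can be removed by the previous step. The correction lies in $\Sch$ by parabolic regularity.
\end{proof}

\subsection{Construction of the Approximate Solutions}

\begin{proposition}\label{PropApp}
There is a family $\Phi_\e=\Phi_0+O(\delta)$ in $\mathcal X$ such that $\mathcal R_\e([\Phi_\e])=O(\delta^\infty)$ and $R_3=0$.
\end{proposition}

\begin{proof}
Start from $\Phi^1=\Phi_0$. Suppose that $\mathcal R_\e([\Phi^n])=[\delta^n\Xi_n]$ with $\Xi_n=O(1)$, and put $\Phi^{n+1}=\Phi^n-\delta^n\mathcal L^{-1}\Xi_n$. Integrate $\mathcal R_\e'$ along the segment from $\Phi^n$ to $\Phi^{n+1}$. Lemma \ref{LemSym} gives $\mathcal R_\e([\Phi^{n+1}])=[O(\delta^{n+1})]$.

Now set $\Phi_\e=\Phi_0-\sum_n1_{\{\e<\e_n\}}\delta^n\mathcal L^{-1}\Xi_n$. As in Borel's lemma, if $\e_n\to0$ fast enough then $\Phi_\e-\Phi^n=O(\delta^n)$ for all $n$. The residual is therefore $O(\delta^\infty)$. Adding to the outer profile an $O(\delta^\infty)$ function affine in $\psi$ makes $R_3$ vanish.
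\end{proof}

\section{Estimates for the Linearized Equations and the Inviscid Limit}

Let $(h,\lambda)=[\Phi_\e]$, and let $L_\e$ be the derivative of $(R_0,R_1,R_2,R_4)$ at this point. It acts on \emph{admissible} pairs $(\varphi,\dot\lambda)$, meaning that $\varphi=0$ and $\varphi_\psi=\dot s$ at $\psi=0$. We regard $L_\e$ as a map from the admissible pairs in $H^{n+4}(\DD)\times\RR^3$ to
\[
H^n(\DD)\times H^{n+3/2}(\TT)\times H^{n+1/2}(\TT)\times\RR^3 ,
\]
and denote the norm of the latter space by $\|\cdot\|_n$. We also put
\[
\varphi_j=\partial_x^j\varphi,\qquad E_j=\|\partial\varphi_j\|_{L^2},\qquad D_j=\delta\|\partial^2\varphi_j\|_{L^2}.
\]
Implicit constants may depend on the number of derivatives, but not on $\e$.

\subsection{Estimates for Derivatives along the Streamlines}

We combine the energy estimate with an estimate whose multiplier is a tangential derivative. Such pairs of estimates are familiar from steady boundary layers over moving walls \cite{GN,FGLT}.

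\begin{lemma}\label{LemTan}
For smooth admissible pairs and $j\le n+2$,
\begin{equation}\label{Tan}
E_j+D_j\lesssim E_0+\Lambda,\qquad \Lambda:=|\dot\lambda|+\delta^{-1}\|L_\e(\varphi,\dot\lambda)\|_n .
\end{equation}
Moreover $L_\e$ is Fredholm of index zero, and for some $C_n$,
\begin{equation}\label{Ell}
\|\varphi\|_{H^{n+4}}\lesssim\delta^{-C_n}(E_0+\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
We linearize the weak form (\ref{Weak}). For $\chi$ with $\chi=\chi_\psi=0$ at $\psi=0$, the result is
\begin{equation}\label{LinWeak}
\begin{split}
&\int_\DD\mathcal A\,\partial\varphi\cdot\partial\chi_x-\e\int_\DD\mathcal B[\partial^2\varphi,\partial^2\chi]-g\int_{\psi=1}\varphi\chi_x\\
&\qquad+\int_\DD\Big(\delta\,b_1[\partial\varphi,\partial^2\chi]+\delta\,b_2[\partial^2\varphi,\partial\chi]+b_3[\partial\varphi,\partial\chi]\Big)=\mathfrak f(\chi).
\end{split}
\end{equation}
The functions $\partial h$, $1/h_\psi$ and $\delta\partial^2h$ are bounded with all their $x$-derivatives. Hence the same is true of the bilinear forms $\mathcal A,\mathcal B,b_1,b_2,b_3$. The variation of the coefficients in the last integral of (\ref{Weak}) gives a boundary term with the factor $\e R_1=O(\delta^\infty)$. We have written it as the integral of a $\psi$-derivative and included it in the $b_i$.

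The functional $\mathfrak f$ consists of the right side of (\ref{Weak}) with $R_i$ replaced by its variation, and of $\int_{\psi=1}(\dot gh+\dot\mu\sin x)\chi_x$. By the trace theorem,
\begin{equation}\label{Src}
|\mathfrak f(\partial_x^j\chi)|\lesssim\Lambda\big(\|\partial\chi\|_{L^2}+\delta\|\partial^2\chi\|_{L^2}\big),\qquad j\le n+2 .
\end{equation}
The physical domains are uniformly smooth. Korn's inequality in them, together with (\ref{Hessian}), gives
\begin{equation}\label{Korn}
\e\|\partial^2\chi\|_{L^2}^2\lesssim\e\int_\DD\mathcal B[\partial^2\chi,\partial^2\chi]+\|\partial\chi\|_{L^2}^2 .
\end{equation}

Differentiate (\ref{LinWeak}) $j$ times in $x$. This gives the same identity for $\varphi_j$, together with terms of the same form in $\varphi_i$, $i<j$, whose coefficients are differentiated.

First test with $\chi=\varphi_j$, or with $\chi=\varphi-\dot s\psi$ if $j=0$. The gravity term vanishes. Since $\mathcal A$ is symmetric, the first term is $-\frac12\int\mathcal A_x\partial\varphi_j\cdot\partial\varphi_j$. In the commutators coming from $\mathcal A$ we move $\partial_x$ off $\chi_x$. By (\ref{Src}), (\ref{Korn}) and Young's inequality,
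\begin{equation}\label{Step1}
D_j\lesssim\sum_{i\le j}E_i+\sum_{i<j}D_i+\Lambda .
\end{equation}

Next test with $\chi=\varphi_{j+1}$, and put $N_j=\sum_{i\le j}(E_i+D_i)$. The first term equals
\[
-\int_\DD\mathcal A\,\partial\varphi_{j+1}\cdot\partial\varphi_{j+1}+O(E_jE_{j+1}).
\]
The second is $O(D_j^2)$, because $\mathcal B$ is symmetric. The gravity term is $g\int_{\psi=1}\varphi_{j+1}^2=O(E_jE_{j+1})$. In every other term that contains $\partial\chi_x$ or $\partial^2\chi$, we integrate by parts once in $x$. All remaining terms on the left are then $O(N_j^2+N_jE_{j+1})$. For $j\le n+1$ the source is $O(\Lambda(N_j+\Lambda))$ by (\ref{Src}). Hence
\begin{equation}\label{Step2}
E_{j+1}\lesssim N_j+\Lambda .
\end{equation}
Induction with (\ref{Step1}) and (\ref{Step2}) proves (\ref{Tan}).

The estimate (\ref{Tan}) controls the traces of $(\varphi,\varphi_\psi)$ on $\partial\DD$ in $H^{n+7/2}\times H^{n+5/2}$. The linearization of $R_0$ has principal part $\e(A:\partial^2)(\mathcal A:\partial^2)$. After rescaling both variables by $\e$ and normalizing, it is uniformly elliptic with uniformly smooth coefficients. The local estimates for its Dirichlet problem give (\ref{Ell}).

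Finally, for fixed $\e$, (\ref{Korn}) gives G\aa rding's inequality in $H^2$ for the negative of the form in (\ref{LinWeak}). So the problem with $\dot\lambda=0$ and without $R_4$ has index zero, and its weak solutions lie in $H^{n+4}$ by elliptic regularity. Adding three unknowns and three conditions does not change the index.
\end{proof}

\subsection{Estimates for Derivatives across the Streamlines}

The next lemma shows that approximate null vectors have the form studied in Section 3. The loss of a fixed power of $\delta$ will do no harm.

\begin{lemma}\label{LemNor}
Suppose that, along a sequence $\e\to0$, smooth admissible pairs satisfy $E_0+|\dot\lambda|\le1$ and $L_\e(\varphi,\dot\lambda)=O(\delta^\infty)$. Then $(\varphi,\dot\lambda)=[\Psi]$ with $\Psi=O(\delta^{-6})$ in $\mathcal X$.
\end{lemma}

\begin{proof}
Let $\theta=-\partial\cdot(\mathcal A\,\partial\varphi)$ be the variation of the vorticity. Up to errors $O(\delta^\infty)$, which we omit,
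\begin{equation}\label{LinV}
\theta_x=\e\,\partial\cdot(A\,\partial\theta+\dot A\,\partial\omega),\qquad \av{a\theta_\psi-h_x\theta_x+(\dot A\,\partial\omega)_2}=0,
\end{equation}
where $\dot A$ is linear in $\partial\varphi$.

\emph{Step 1: regularity on the scale $\delta$.} Put $Z=\delta\partial_\psi$. We claim that
\begin{equation}\label{Crude}
\|\partial_x^jZ^k\varphi\|_{L^2(\DD)}\lesssim1\qquad\text{for all }j,k .
\end{equation}
For $k\le2$ this follows from (\ref{Tan}). The first equation in (\ref{LinV}), multiplied by $\delta^2$, expresses $Z^4\varphi$ as a combination of the $\partial_x^jZ^k\varphi$ with $k\le3$. The coefficients are bounded with all their $(\partial_x,Z)$-derivatives. Fourier series in $x$ and interpolation in $\psi$ give
\[
\|\partial_x^jZ^3w\|_{L^2}^2\lesssim\|\partial_x^{2j}Z^2w\|_{L^2}\big(\|Z^4w\|_{L^2}+\|Z^2w\|_{L^2}\big).
\]
Apply this to $w=\varphi_i$ and use the equation differentiated $i$ times in $x$. We obtain $\sum_{l\le i}\|Z^4\varphi_l\|\lesssim1+\sum_{l\le i}\|Z^4\varphi_l\|^{1/2}$. This proves (\ref{Crude}) for $k\le4$. Applying powers of $Z$ to the equation gives the rest.

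\emph{Step 2: regularity outside the layers.} Fix $0<\gamma\le\frac12$. Put $\rho=\delta^{1-\gamma}$ and $\DD_\rho=\TT\times(\rho,1-\rho)$. For each fixed $t>0$, all derivatives of $h$ are bounded on $\DD_{t\rho}$. Let $e_k$ be the infimum of the numbers $e\ge0$ such that
\[
\|\partial_x^j\partial_\psi^i\varphi\|_{L^2(\DD_{t\rho})}=O(\delta^{-e})\qquad\text{for all }j\ge0,\ i\le k,\ t>0 .
\]
By (\ref{Crude}), $e_k\le k$. Let $k\ge2$. By the definition of $\theta$, the derivative $\partial_\psi^{k+1}\varphi$ is controlled by $\partial_\psi^{k-1}\theta$ and by terms counted in $e_k$.

Apply $\partial_x^j\partial_\psi^{k-2}$ to the first equation in (\ref{LinV}), and test with $\zeta^2\partial_x^j\partial_\psi^{k-2}\theta$. Here $\zeta=\zeta(\psi)$ is a cutoff, supported in $\DD_{t\rho/2}$ and equal to $1$ on $\DD_{t\rho}$, with $|\zeta'|\lesssim1/\rho$. The left side integrates to zero exactly, so the factor $\e$ cancels. We obtain the Caccioppoli inequality
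\[
\|\zeta\,\partial\,\partial_x^j\partial_\psi^{k-2}\theta\|_{L^2}\lesssim\sum_{i<j}\|\zeta\,\partial\,\partial_x^i\partial_\psi^{k-2}\theta\|_{L^2}+\rho^{-1}\delta^{-e}\qquad\text{for every }e>e_k .
\]
Induction on $j$ gives
\begin{equation}\label{e1}
e_{k+1}\le e_k+1-\gamma .
\end{equation}

On the other hand, the first equation in (\ref{LinV}) can be integrated in $x$. It shows that $\theta-\av\theta$ is $\delta^2$ times an expression with at most four $\psi$-derivatives of $\varphi$. The second equation expresses $\av a\av\theta_\psi$ through $(\theta-\av\theta)_\psi$ and terms with at most two $\psi$-derivatives of $\varphi$. Differentiating these relations and using (\ref{e1}) twice, we find
\[
e_{k+1}\le\max\{e_k,\ e_{k+3}-2\}\le\max\{e_k,\ e_{k+1}-2\gamma\}.
\]
Therefore $e_{k+1}\le e_k$, and $e_k\le2$ for all $k$. By the Sobolev embedding, all derivatives of $\varphi$ are uniformly $O(\delta^{-3})$ on $\DD_{\delta^{1-\gamma}}$, for every $\gamma\in(0,\frac12]$.

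\emph{Step 3: the decomposition.} Let $\varphi^e$ be Seeley's extension \cite{Se} of $\varphi$ from $\DD_{\sqrt\delta}$ to $\DD$. This extension operator is bounded in every $C^k$, so $\varphi^e=O(\delta^{-3})$.

The difference $w=\varphi-\varphi^e$ vanishes on $\DD_{\sqrt\delta}$. By Step 2 and Taylor's formula of high order, $w=O(\delta^\infty)$ on $\DD_{\delta^{1-\gamma}}$. By Step 1, $\partial_x^jZ^kw$ is uniformly $O(\delta^{-3})$ on $\DD$.

Regard the two parts of $w$ as functions of $Y=\psi/\delta$ and $Y=(1-\psi)/\delta$, extended by zero. Their seminorms with weight $Y^N$ are $O(\delta^{-3-N\gamma})$ for every $\gamma\in(0,\frac12]$. So both parts are $O(\delta^{-4})$ in $\Sch$. Dividing them by $\delta$ and $\delta^2$ gives the layer profiles of $\Psi$.
\end{proof}

\subsection{Existence and Convergence of the Navier-Stokes Waves}

\begin{proposition}\label{PropInv}
There is $n_0$ such that for $n\ge n_0$ and all small $\e$, the operator $L_\e$ is invertible and $\|L_\e^{-1}\|\lesssim\delta^{-C_n'}$ for some $C_n'$.
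\end{proposition}

\begin{proof}
By Lemma \ref{LemTan} and density, it suffices to find $n_0$ such that
\[
E_0+|\dot\lambda|\le\delta^{-n_0}\|L_\e(\varphi,\dot\lambda)\|_{n_0}
\]
for all smooth admissible pairs and all small $\e$. Suppose that there is no such $n_0$. Then for each $n$ there are $\e_n<1/n$ and a pair with $E_0+|\dot\lambda|=1$ and $\|L_{\e_n}(\varphi,\dot\lambda)\|_n<\delta_n^n$. Along this sequence $L_\e(\varphi,\dot\lambda)=O(\delta^\infty)$. By Lemma \ref{LemNor}, $(\varphi,\dot\lambda)=[\Psi]$ with $\Psi=O(\delta^{-6})$.

Assume that $\Psi=O(\delta^m)$ for some integer $m$. By Lemma \ref{LemSym},
\[
[\mathcal L\Psi+O(\delta^{m+1})]=\mathcal R_\e'([\Phi_\e])[\Psi]=O(\delta^\infty).
\]
Then (\ref{Uniq}) gives $\mathcal L\Psi=O(\delta^{m+1})$, and Lemma \ref{LemIso} gives $\Psi=O(\delta^{m+1})$. By induction $\Psi=O(\delta^\infty)$. This contradicts $E_0+|\dot\lambda|=1$.
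\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Fix $n\ge\max\{n_0,2\}$. For an admissible pair $X\in H^{n+4}\times\RR^3$, let $\mathcal N(X)$ be the value of $(R_0,R_1,R_2,R_4)$ at $[\Phi_\e]+X$. On a small ball independent of $\e$, the function $h_\psi$ stays bounded below. There $\mathcal N$ is smooth, and its second derivative is bounded by a fixed power of $1/\delta$.

By Propositions \ref{PropApp} and \ref{PropInv}, for every large $N$ and all small $\e$, the map $X\mapsto X-L_\e^{-1}\mathcal N(X)$ is a contraction of the ball of radius $\delta^N$. Its fixed point solves (\ref{Sys}), and it is smooth by elliptic regularity. By uniqueness, the fixed points obtained for different $n$ and $N$ coincide when $\e$ is small. Hence $X=O(\delta^\infty)$. We include $X$ in the outer profile and in $\lambda$, and the theorem follows.
\end{proof}

\section{Small Amplitude Waves and the Mass Transport Velocity}

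In this section we solve the limit problem near the flat state and compute the drift.

\subsection{Existence of Bed Layers and Selected Waves}

The first lemma is close to the perturbative results of \cite{DIN}. We include a proof because we need nondegeneracy.

\begin{lemma}\label{LemBed}
There is an absolute constant $\sigma_0>0$ such that every smooth $U>0$ with $\|U/\av U-1\|_{C^2}\le\sigma_0$ has a nondegenerate bed layer. This layer depends analytically on $U$, and $(\beta,c)=(0,U)$ when $U$ is constant.
\end{lemma}

\begin{proof}
Rescale $U,V,c$ by $\av U$, $\beta$ by $\av U^2$, and $Y$ by $\av U^{1/2}$. This reduces the problem to $\av U=1$. The map
\[
(\beta,c,U)\mapsto\big(\beta_x-\sqrt{U^2+2\beta}\,\beta_{YY},\ 2\beta|_{Y=0}+U^2-c^2\big)
\]
is analytic near $(0,1,1)$, from $\mathcal C^{5/2}_{1/2}\times\RR\times C^2$ to $\mathcal C^{1/2}_{1/2}\times C^{5/4}$. Its derivative in $(\beta,c)$ at that point is invertible by Lemma \ref{LemHeat}. The implicit function theorem gives a solution at which this derivative is still invertible. Local parabolic estimates show that $\beta$ is smooth and that all its derivatives are $O(e^{-Y/2})$.

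A solution $\dot\beta\in\Sch$ of the linearized problem satisfies $\dot\beta_x-U\dot\beta_{YY}\in\mathcal C^{1/2}_{1/2}$. By Lemma \ref{LemHeat} it lies in $\mathcal C^{5/2}_{1/2}$. Hence $(\dot\beta,\dot c)=0$.
\end{proof}

For the outer flow we add the term $\mu\sin x$ to the Bernoulli condition and substitute
\[
h=H\psi+\alpha\xi,\qquad \mu=\alpha m,\qquad B=\frac{c_0^2}2+gH+\alpha b,\qquad G=\alpha^2G_0 .
\]
Since $a\kappa q=h_{xx}/h_\psi^2$, the problem (\ref{Sel}), (\ref{Euler}) divided by $\alpha$ becomes
\begin{equation}\label{Blow}
\left\{\begin{array}{l}
\displaystyle-\mathcal A(\partial h):\partial^2\xi=-\frac{2\av{\xi_{xx}h_\psi^{-2}}}{\av a}\bigg|_{\psi=1}+\alpha G_0\int_\psi^1\frac{\mathrm d\psi}{\av a}\quad\text{in }\DD,\\[12pt]
\alpha^{-1}(K-c_0^2/2)+g\xi+m\sin x=b\quad\text{at }\psi=1,\\[4pt]
\xi|_0=0,\qquad \av{\xi|_1}=0,\qquad \av{\xi|_1\cos x}=\frac12,\qquad \av{\xi|_1\sin x}=0 .
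\end{array}\right.
\end{equation}
This system is analytic in $(\xi,g,m,b,\alpha)\in C^{2,1/2}(\overline\DD)\times\RR^4$ wherever $h_\psi>0$, including at $\alpha=0$.

\begin{lemma}\label{LemSmall}
For $\alpha=0$, the only solution of (\ref{Blow}) is
\[
\xi_0=\frac{\sinh(H\psi)}{\sinh H}\cos x,\qquad g_0=c_0^2\coth H,\qquad m=b=0 .
\]
The derivative in $(\xi,g,m,b)$ is invertible there. The resulting local branch has $m=0$ and $\xi$ even, and for small $\alpha\neq0$ it consists of nondegenerate selected waves.
\end{lemma}

\begin{proof}
For $\alpha=0$, the function $\xi$ is harmonic in $(x,y)$, where $y=H\psi$. The surface condition reads $-c_0^2\xi_y+g\xi+m\sin x=b$. The last line of (\ref{Blow}) fixes the modes $0$ and $\pm1$, and these determine $b$, $g$ and $m$. The other modes vanish, because $n\coth nH>\coth H$ for $n\ge2$.

The linearized surface condition is
\[
-c_0^2\dot\xi_y+g_0\dot\xi+\dot g\cos x+\dot m\sin x=\dot b .
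\]
The same argument shows that the kernel is trivial, and the index is zero as in Lemma \ref{LemIso}. So the implicit function theorem applies, and the solutions are smooth by elliptic regularity.

The system is invariant under $(x,m)\mapsto(-x,-m)$. Local uniqueness therefore gives $m=0$ and $\xi$ even. For $\alpha\ne0$ the substitution is invertible, so invertibility of the derivative implies nondegeneracy.
\end{proof}

\subsection{The Formulas of Longuet-Higgins}

\begin{proof}[Proof of Theorem \ref{Thm4}]
Lemmas \ref{LemSmall} and \ref{LemBed} give the wave and its bed layer, and both depend smoothly on $\alpha$. Replacing $\alpha$ by $-\alpha$ translates them by $\pi$. Hence $c$, $g$ and all means in $x$ are even in $\alpha$, and it suffices to compute up to $O(\alpha^3)$. By Theorem \ref{Thm2}, the limits in (\ref{LHin}) and (\ref{LHbed}) are $c-\av{h_\psi}^{-1}$ and $c-\av{1/V}^{-1}$.

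\emph{The bed layer.} Since $h=y+k\sinh y\cos x+O(\alpha^2)$, the first order parts of $U,\beta,V$ are
\[
U_1=-c_0k\cos x,\qquad \beta_1=c_0^2k\,e^{-r}\cos(x-r),\qquad V_1=U_1+\beta_1/c_0 .
\]
The mean of (\ref{Bed}) is $\av{V\beta_{YY}}=0$. Also $\av{\beta_1\partial_Y^2\beta_1}=\av{\beta_1\partial_x\beta_1}/c_0=0$. Integrating twice from infinity, we get
\[
\av\beta=-\frac{\av{U_1\beta_1}}{c_0}+O(\alpha^3)=\frac{c_0^2k^2}2e^{-r}\cos r+O(\alpha^3).
\]
Furthermore
\begin{gather*}
\av{V^2}=c^2+2\av\beta-2\av\beta|_{Y=0},\qquad \av{V_1^2}=\frac{c_0^2k^2}2\big(1-2e^{-r}\cos r+e^{-2r}\big),\\
\av{1/V}^{-1}=\av{V^2}^{1/2}-\frac{3\av{V_1^2}}{2c_0}+O(\alpha^3).
\end{gather*}
These relations give (\ref{LHbed}). Letting $Y\to\infty$, we see that $c-\av{h_\psi}^{-1}=\frac54c_0k^2+O(\alpha^3)$ at $\psi=0$.

\emph{The interior.} By (\ref{Sel}),
\[
F=-2c_0\alpha^2\coth H+G(H-y)+O(\alpha^3).
\]
By (\ref{Hod}) we have $\av K_\psi=F$, and
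\[
\av K=\frac12\av{h_\psi}^{-2}+\frac{c_0^2k^2}4(2\cosh2y+1)+O(\alpha^3).
\]
Since $\av{h_\psi}^{-1}=c_0+O(\alpha^2)$ and $\mathrm d\psi=c_0\dd y$, it follows that
\[
c-\av{h_\psi}^{-1}=\frac54c_0k^2+\frac{c_0k^2}2(\cosh2y-1)-\int_0^yF\dd y+O(\alpha^3).
\]
This is (\ref{LHin}).
\end{proof}

\section{Large Amplitude Waves in Sufficiently Deep Water}

In this section $G=0$. We continue the local branch globally, and show that in deep water the bed layer stays within the range of Lemma \ref{LemBed}.

\subsection{A Global Curve of Selected Waves}

We use the analytic continuation theorem of Dancer \cite{Da} and Buffoni and Toland \cite[Theorem 9.1.1]{BT}, with the compactness hypothesis in the form given in \cite{CSV}:

\medskip
{\it Let $\mathcal G(X,\alpha)$ be a real analytic map between Banach spaces, defined on an open set exhausted by closed bounded sets $\mathcal Q_j$. Suppose that its zero set meets each $\mathcal Q_j$ in a compact set, that $\mathcal G_X$ is Fredholm of index zero at every zero, and that $\mathcal G_X$ is invertible at a zero $(X_0,0)$. Then the local branch with $\alpha\ge0$ extends to a continuous curve of zeros, parametrized by $t\in[0,\infty)$, on which $\mathcal G_X$ is invertible outside a set of $t$ with no finite accumulation point. The curve either eventually leaves every $\mathcal Q_j$, or is a closed loop through $(X_0,0)$. A point with $\alpha\neq0$ at which $\mathcal G_X$ is invertible is not visited twice before the loop closes.}
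\medskip

The theorem is usually stated for bifurcation from a line of trivial solutions. The form above follows by applying it to the map $(X,\alpha)\mapsto(\mathcal G(X,\alpha),\alpha(\nu-\alpha))$ with parameter $\nu$.

\begin{lemma}\label{LemGlob}
For every $H>0$, the branch of Lemma \ref{LemSmall} extends to a curve of solutions of (\ref{Blow}), with $\xi$ even and $m=0$, that leaves every set
\[
\mathcal Q_j=\{\|\xi\|_{C^{2,1/2}}+|g|+|b|+|\alpha|\le j,\ \ h_\psi\ge1/j\}.
\]
It satisfies part (1) of Theorem \ref{Thm3}. Its waves are nondegenerate outside a set of $t$ with no finite accumulation point.
\end{lemma}

\begin{proof}
We apply the theorem to (\ref{Blow}), restricted to even $\xi$ and $m=0$. The index is zero as in Lemma \ref{LemIso}. Differentiation in $x$ shows that $f=\xi_x$ solves
\begin{equation}\label{Stek}
\partial\cdot(\mathcal A\,\partial f)=0,\qquad f|_{\psi=0}=0,\qquad (\mathcal A\,\partial f)_2=gf\quad\text{at }\psi=1 .
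\end{equation}
On $\mathcal Q_j$, Schauder estimates bound $\xi_x$ in $C^{2,1/2}$, and the equation then bounds $\xi_{\psi\psi}$ in $C^{1,1/2}$. This gives the required compactness. Iterating the argument shows that all solutions are smooth.

Suppose that $\alpha(t)$ vanishes for some $t>0$, and take the first such $t$. By Lemma \ref{LemSmall}, the curve is then back at its starting point. It has arrived there along the local branch with $\alpha>0$, whose points it has therefore visited twice. This is impossible. So $\alpha(t)>0$ for $t>0$, and the curve is not a loop.

Regard (\ref{Stek}) as a Steklov eigenvalue problem for odd $f$, that is, as a problem on $0<x<\pi$ with Dirichlet conditions on the sides. Its eigenvalues depend continuously on $h\in C^1$. The first one is positive and simple, and its eigenfunction has one sign. At $t=0$ this eigenvalue is $g_0$. Since $g(t)$ is always an eigenvalue, it is always the first one. Hence $g>0$, and $\eta$ is monotone on $(0,\pi)$. It decreases there because $\alpha>0$, and $\varpi<0$ by (\ref{Vort}).

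It remains to check nondegeneracy at points where the derivative of the restricted system is invertible. The linearized problem splits into an even and an odd part, and the even part has trivial kernel. In the odd part $\dot F=0$, and $\varphi$ solves (\ref{Stek}) with the additional boundary term $\dot\mu\sin x$. Testing with $\xi_x$ gives $\dot\mu=0$, since $\av{\xi_x|_1\sin x}=-\frac12$. By simplicity, $\varphi$ is a multiple of $\xi_x$. The condition $\av{\varphi|_1\sin x}=0$ then gives $\varphi=0$.
\end{proof}

\subsection{Estimates for the Wave Height and the Velocity at the Bed}

For a wave on the curve, let $d=\eta(\pi)$ be the depth at the trough, and let $l=\eta(0)-\eta(\pi)$ be the wave height.

\begin{lemma}\label{LemHeight}
Along the curve, $l\le l_0$, where $l_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Assume $l\ge4$. All constants in this proof are absolute. Let $q_*$ be the speed at the trough. On $\Sigma$, Bernoulli's condition makes $q^2$ a positive decreasing affine function of $z$. Therefore
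\[
2gl\le q_*^2,\qquad q_*^2\,\frac{d+l-z}{l}\le q^2\le q_*^2 .
\]
By monotonicity, $\Sigma$ has length at most $2\pi+2l$. So the integrals of $q$ over $\Sigma$ and over $\Sigma\cap\{z>d+l/2\}$ are both comparable to $lq_*$. The right side of (\ref{Vort}) is at most $4\pi gl$ in absolute value, and hence $|\varpi|\lesssim q_*/l$.

For $z_1\ge d$, let $\Gamma(z_1)$ be the integral of $u$ over the section $\Omega\cap\{z=z_1\}$. The divergence theorem for $\triangle\psi=\varpi$ gives
\[
\Gamma(z_1)=\int_{\Sigma\cap\{z>z_1\}}q\dd\ell+|\varpi|\,\big|\Omega\cap\{z>z_1\}\big| .
\]
Thus $0\le\Gamma\lesssim lq_*$ everywhere, and $\Gamma\gtrsim lq_*$ for $z_1\le d+l/2$.

Let $w=1-\psi$, extended by zero above $\Sigma$. Since $\int w(x,z_1)\dd x=\int_{z_1}^{d+l}\Gamma$, we obtain
\[
\int w(x,d)\dd x\lesssim l^2q_*\lesssim\int w(x,d+l/4)\dd x .
\]
In the half strip $\{|x|<\pi,\ z>d\}$, the function $w$ is nonnegative and vanishes on the sides. It is subharmonic, because $\varpi<0$. The Poisson kernel of this half strip is $O(e^{-(z-d)/2})$ for $z\ge d+1$. Hence $1\lesssim e^{-l/8}$, which bounds $l$.
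\end{proof}

\begin{lemma}\label{LemU}
Along the curve, the Fourier coefficients of $U$ satisfy $|\hat U_n|\le\av U/\cosh nd$. Moreover $\av U\le2/d$ and $|\varpi|\le2/d^2$.
\end{lemma}

\begin{proof}
For $0\le z\le d$ we have
\[
u(x,z)=\av U+\varpi z+\sum_{n\ne0}\hat U_n\cosh(nz)\,e^{inx}.
\]
The Fourier coefficients of the positive function $u(\cdot,d)$ are bounded by its mean. This mean is $\av U+\varpi d\in(0,\av U]$, which proves the first claim and gives $|\varpi|\le\av U/d$. Finally,
\[
1\ge\av{\psi(\cdot,d)}=\av Ud+\varpi d^2/2\ge\av Ud/2 .\qedhere
\]
\end{proof}

\subsection{Approach to Stagnation}

\begin{proof}[Proof of Theorem \ref{Thm3}]
By Lemma \ref{LemU}, there is an absolute constant $d_0$ such that $d\ge d_0$ implies $\|U/\av U-1\|_{C^2}\le\sigma_0$. Put $H_0=d_0+l_0$. For $H\ge H_0$, Lemma \ref{LemHeight} gives $d\ge H-l_0\ge d_0$ along the whole curve. Parts (1) and (3) now follow from Lemmas \ref{LemGlob} and \ref{LemBed}.

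For part (2), we first bound $g$ and the speed, with constants depending only on $H$. By Lemma \ref{LemU}, the quantities
\[
\int_\Sigma q\dd\ell=2\pi\av U+\varpi|\Omega|,\qquad \int_\Omega q^2=\int_\Sigma q\dd\ell-\varpi\int_\Omega\psi
\]
are bounded. By (\ref{Hess}), the Rayleigh quotient of (\ref{Stek}) is
\[
\int_\Omega u^2|\nabla f|^2\Big/\int_\Sigma f^2\dd x .
\]
The test function $f=\min\{z,d\}\sin x$ shows that $g$ is bounded. The speed at the crest is at most $\frac1{2\pi}\int_\Sigma q\dd\ell$. Bernoulli's condition and Lemma \ref{LemHeight} then bound $q$ on $\Sigma$, and Lemma \ref{LemU} bounds it on the bed. Since $u$ and $v$ are harmonic, $q$ is bounded in $\Omega$.

Suppose now that $u\ge u_0>0$ along the curve. Then $|\partial h|$ and $1/h_\psi$ are bounded, so (\ref{Stek}) is uniformly elliptic. De Giorgi's theorem and Caccioppoli's inequality, applied to $h_x$ up to the boundary, give
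\[
\int_{\DD\cap B_\rho}|\partial h_x|^2\lesssim\rho^{2\gamma}
\]
for some $\gamma>0$ and all small discs $B_\rho$. By the equation $\mathcal A:\partial^2h=-\varpi$, the same bound holds for $h_{\psi\psi}$. Morrey's lemma bounds $\partial h$ in $C^\gamma$, and Schauder estimates then bound $h$ in every $C^k$.

So $h$ stays in a compact set of smooth functions with $h_\psi>0$. The function $\xi_x$ is the first eigenfunction of (\ref{Stek}), normalized by $\av{\xi_x|_1\sin x}=-\frac12$. Since this eigenfunction has one sign on $0<x<\pi$, it depends continuously on $h$ with this normalization. Hence $\xi|_1$ is bounded in $C^{2,1/2}$. The Dirichlet problem in (\ref{Blow}) then bounds $\xi$ in $C^{2,1/2}(\overline\DD)$, and $b$ and $\alpha$ are bounded as well. The curve therefore stays in one set $\mathcal Q_j$, contrary to Lemma \ref{LemGlob}.
\end{proof}

\appendix

\section{Derivation of the Equations along Streamlines and Their Weak Form}

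This appendix contains the computations used in Sections 1--4. The physical derivatives are
\[
\nabla=\Big(\partial_x-\frac{h_x}{h_\psi}\partial_\psi,\ \frac1{h_\psi}\partial_\psi\Big),\qquad \mathrm dz=h_x\dd x+h_\psi\dd\psi ,
\]
and (\ref{Hod}) follows. Let $W(\partial h)=(1+h_x^2)/(2h_\psi)$. Its gradient is $W'=(v,-K)$, so
\begin{equation}\label{Hess}
\omega=-\partial\cdot W'(\partial h)=-\mathcal A:\partial^2h,\qquad \mathcal A:=W''(\partial h)=h_\psi^{-2}A .
\end{equation}
Since $h_\psi>0$ and $\det A=1$, both $A$ and $\mathcal A$ are positive definite.

\begin{lemma}\label{LemA1}
For $h_\psi>0$, the problem (\ref{NS}), (\ref{Norm}) is equivalent to (\ref{Sys}).
\end{lemma}

\begin{proof}
Identify vector fields with $1$-forms. Then $\uu\cdot\nabla\uu$ corresponds to $\mathrm dK-\omega\dd\psi$, and $\triangle\uu$ corresponds to $J\dd x-I\dd\psi$. The momentum equation becomes
\begin{equation}\label{Form}
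\mathrm d(p+K)=\e(J+G)\dd x+(\omega-\e I)\dd\psi .
\end{equation}
The right side is closed exactly when $R_0=0$. It has a periodic primitive if in addition $\av J+G=0$ at $\psi=1$, which is the mean of $R_2=0$.

On $\Sigma$ we have $\uu=q\tau$, where $\tau$ is the unit tangent and $\partial_\ell\tau=\kappa\nn$. Hence $\nn\cdot\partial_\tau\uu=\kappa q$ and $\tau\cdot\partial_\tau\uu=\partial_\ell q$. Since $\omega=\tau\cdot\partial_\nn\uu-\nn\cdot\partial_\tau\uu$ and $\nabla\cdot\uu=0$,
\begin{equation}\label{Stress}
2\tau\cdot\St\uu\,\nn=\omega+2\kappa q,\qquad \nn\cdot\St\uu\,\nn=-\frac{q_x}{\sqrt{1+h_x^2}} .
\end{equation}
So the tangential stress condition is $R_1=0$. By (\ref{Form}), the $x$-derivative of the normal stress condition is $R_2=0$. The additive constant is absorbed into $p$. The conditions on the bed and (\ref{Norm}) are $R_3=0$ and $R_4=0$.
\end{proof}

Let $\mathsf M=\partial(x,\psi)/\partial(x,z)$, which is a smooth function of $\partial h$. By the chain rule,
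\begin{equation}\label{Hessian}
\nabla^2\chi=\mathsf M^{\top}\Big(\partial^2\chi-\frac{\chi_\psi}{h_\psi}\partial^2h\Big)\mathsf M,\qquad \nabla^2\psi=-\frac1{h_\psi}\mathsf M^{\top}(\partial^2h)\mathsf M .
\end{equation}
For symmetric matrices $P_1,P_2$, define $\mathcal B[P_1,P_2]=2(\mathsf M^{\top}P_1\mathsf M)^\circ:(\mathsf M^{\top}P_2\mathsf M)^\circ$, where $^\circ$ denotes the trace-free part.

\begin{lemma}\label{LemA2}
Let $h$ be any smooth function with $h_\psi>0$, and let $\chi=\chi_\psi=0$ at $\psi=0$. Then
\begin{equation}\label{Weak}
\begin{split}
&\int_\DD W'(\partial h)\cdot\partial\chi_x-\e\int_\DD\mathcal B\Big[\partial^2h,\ \partial^2\chi-\frac{\chi_\psi}{h_\psi}\partial^2h\Big]-\int_{\psi=1}\big((gh+\mu\sin x)\chi_x+\e G\chi\big)\\
&\qquad=-\int_\DD R_0\chi+\int_{\psi=1}R_2\chi+\e\int_{\psi=1}R_1(a\chi_\psi-h_x\chi_x).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
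Let $\ww$ be the velocity field with stream function $\chi$. We show that both sides equal
\begin{equation}\label{Phys}
\int_\Omega\Big((\uu\cdot\nabla\uu-\e Ge_1)\cdot\ww+2\e\,\St\uu:\St\ww\Big)+\int_\Sigma(g\eta+\mu\sin x)\,\ww\cdot\nn\dd\ell .
\end{equation}
For any $1$-form $\varsigma$ we have $\varsigma\cdot\ww\dd x\wedge\mathrm dz=\varsigma\wedge\mathrm d\chi$. On $\Sigma$,
\[
\ww\cdot\nn\dd\ell=-\chi_x\dd x,\qquad \ww\cdot\tau\dd\ell=(a\chi_\psi-h_x\chi_x)\dd x .
\]

The inertial term in (\ref{Phys}) is $\int_\DD(K_x\chi_\psi-v_x\chi_x)=\int_\DD W'\cdot\partial\chi_x$. Also $\St\uu:\St\ww=(\nabla^2\psi)^\circ:(\nabla^2\chi)^\circ$. With (\ref{Hessian}), this shows that (\ref{Phys}) equals the left side of (\ref{Weak}).

On the other hand, integrating the viscous term by parts turns the integral over $\Omega$ into $\int_\DD\varsigma\wedge\mathrm d\chi+2\e\int_\Sigma\St\uu\,\nn\cdot\ww\dd\ell$, where
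\[
\varsigma=\mathrm dK-\e(J+G)\dd x-(\omega-\e I)\dd\psi .
\]
One more integration by parts gives
\[
\int_\DD\varsigma\wedge\mathrm d\chi=-\int_\DD R_0\chi+\int_{\psi=1}\big(K_x-\e(J+G)\big)\chi .
\]
Inserting (\ref{Stress}) in the boundary terms, we obtain the right side of (\ref{Weak}).
\end{proof}

\end{document}
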